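\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\cc}{\mathbb{C}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\title{Stability for all but finitely many Brill--Noether curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the normal bundle of a general complex Brill--Noether curve of genus at least two is stable, with finitely many exceptions in total as the degree, the genus, and the ambient dimension vary. This was conjectured by Coskun, Larson, and Vogt.
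\end{abstract}

\maketitle

\section{Introduction}

A curve $C\subset\pp^r$ moves according to its normal bundle $N_C$. A subbundle of large slope is a set of directions in which $C$ moves with unusual freedom, and it often reveals a special surface containing $C$. This leads to a basic problem.

\begin{question}
When is the normal bundle of a general curve in projective space stable?
\end{question}

Brill--Noether theory gives ``general'' a precise meaning. A general curve of genus $g$ has a nondegenerate map of degree $d$ to $\pp^r$ exactly when
\[\rho(d,g,r)=g-(r+1)(g-d+r)\geq 0,\]
and these maps then lie in a single component of the space of stable maps. Its members are called \emph{BN-curves}. In genus $0$ and $1$, the classification of vector bundles rules out stability infinitely often. In higher genus, Coskun, Larson, and Vogt expect only sporadic failures \cite[Conjecture 5.24]{survey}.

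\begin{conj}\label{conj}
For all but finitely many triples $(d,g,r)$ with $g\geq2$, $r\geq 3$, and $\rho(d,g,r)\geq0$, a general BN-curve of degree $d$ and genus $g$ in $\pp^r$ has stable normal bundle.
\end{conj}

Larson and Vogt \cite{lv}, building on \cite{aly}, proved that in characteristic zero $N_C$ satisfies interpolation, with five exceptions. This implies that no subbundle has slope greater than $\lceil\mu(N_C)\rceil$. It gives semistability when $\mu(N_C)$ is an integer, but it does not detect smaller differences of slope.

Exact results fall into two groups. The first fixes $r$. The exceptions are known for $r=3$ \cite{clv3} and $r=4$ \cite{cjl}. Coskun and Smith \cite{cs} proved that for each fixed $r$, stability fails for only finitely many $(d,g)$ with $g\geq 2$; their bounds grow with $r$. The second group treats particular complete embeddings. Semistability is known for elliptic normal curves \cite{el} and for general canonical curves of genus at least $7$ \cite{clvcan}. Du and Sun \cite{ds} recently proved stability for every complete embedding of degree at least $16g^2+5g+1$. Liu \cite{liu} also studies semistability with $g$ fixed and $r$ varying. We settle the conjecture.

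\begin{thm}\label{thm:conj}
Conjecture~\ref{conj} holds over $\cc$.
\end{thm}

By the theorem of Coskun and Smith, Theorem~\ref{thm:conj} follows from our main result, which says that large projective spaces contain no exceptions.

\begin{thm}\label{thm:main}
There is an integer $r_0$ with the following property. If $r\geq r_0$, $g\geq2$, and $\rho(d,g,r)\geq0$, then a general BN-curve of degree $d$ and genus $g$ in $\pp^r_\cc$ has stable normal bundle.
\end{thm}

For canonical curves, this proves the conjecture of Aprodu, Farkas, and Ortega \cite{afo} in all sufficiently large genera. The proof uses characteristic zero. It does not produce an explicit $r_0$, so it does not determine the list of exceptions.

When $r$ is unbounded, one cannot finish an induction by checking finitely many base cases. We replace those checks with two methods.
\begin{enumerate}
\item In large genus, we bound the degree of every quotient of $N_C$ whose rank is a positive fraction of $r$. The input is the existence of hyperbolic surfaces with large systole. We then make a destabilizing subbundle move, and add up its positions until the bound is violated.
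\item In fixed genus, we run the Euclidean algorithm on the rank and degree of $N_C$. Stability for two Farey neighbors, with a little room to spare, implies stability for all slopes between them. By compactness it is enough to study sequences converging to a single slope.
\end{enumerate}

\subsection*{Structure of the paper}
Section~\ref{sec:ex} recalls some exceptions, and Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:overview} divides Theorem~\ref{thm:main} into two statements and outlines their proofs, which fill the remaining sections.

\section{Counterexamples}\label{sec:ex}

The following known examples show that Conjecture~\ref{conj} needs its exceptions.

A curve of genus $2$ and degree $r+2$ in $\pp^r$ lies on the scroll swept out by its hyperelliptic pencil, where it has self-intersection $12$. This exceeds $\mu(N_C)=(r^2+3r+4)/(r-1)$ for $3\leq r\leq 6$. General canonical curves of genus $4$ and $5$ are complete intersections, so their normal bundles split. In $\pp^4$ the full list of exceptions is $(d,g)=(6,2),(7,3),(8,5),(9,6),(10,7)$ \cite{cjl}.

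\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
We work over $\cc$, with $g\geq2$. ``General'' means outside a countable union of proper closed subsets; this is harmless because stability is open. If a bundle $E$ specializes to $E_0$, possibly in several steps, then every subsheaf of $E$ has a limit in $E_0$ with the same rank and degree.

For a sheaf $F$ on a curve, define its \emph{excess} and its shifted slope by
\[e(F)=\deg F-2\rk F,\qquad \sigma(F)=e(F)/\rk F=\mu(F)-2.\]
Subscripts $\min$ and $\max$ refer to the Harder--Narasimhan (HN) filtration. The \emph{margin} of $F\subset E$ is
\[m(F)=\sigma(E)\rk F-e(F).\]
Call $F$ \emph{intermediate} if $0<\rk F<\rk E$. Thus $E$ is stable when all intermediate subsheaves have positive margin.

\subsection{Systems}
Let $V\subset H^0(L)$ define an immersion $C\to\pp^r$ of degree $d$. Put $n=r-1$ and $E_V=N_C\otimes L^{-1}$. There is an exact sequence
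\begin{equation}\label{eq:jets}
0\to E_V^\vee\to V\otimes\O\to P^1(L)\to0,
\end{equation}
where $P^i(L)$ is the bundle of $i$-jets. So the fiber of $E_V^\vee$ at $x$ is $V(-2x)$. Write $c$ for the codimension of $V$ in $H^0(L)$, and $s=h^1(L)$. Then $E_V$ has rank $n$ and excess
\[\delta=4g+2c-2s.\]
For a general BN-curve we have $cs=0$ and $s\leq g/(r+1)$.

\begin{defin}
Let $L$ be any line bundle. A \emph{system} is a subbundle $G\subset H^0(L)\otimes\O$ with $G_x\subset H^0(L(-2x))$ for all $x$. It has \emph{order at least $\nu$} if $G_x\subset H^0(L(-\nu x))$ for all $x$. We write $e^*(G)=e(G^\vee)$.
\end{defin}

The annihilator $G$ of a subsheaf $F\subset E_V$ is a system of rank $n-\rk F$. It satisfies $e(F)\leq\delta-e^*(G)$, with equality if $F$ is saturated.

A nonzero system gives a map $p_1^*G\to p_2^*L(-2\Delta)$ on $C\times C$. Let $\Gamma(G)$ be the part of its divisorial zero locus that dominates the second factor. Each component of $\Gamma(G)$ also dominates the first factor. For general $y$, evaluation at $y$ maps $G$ onto $\O(-2y-\Gamma(G)_y)$. The kernel $G(-y)$ is a system of rank one less, and
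\begin{equation}\label{eq:project}
e^*(G(-y))=e^*(G)-\deg\Gamma(G)_y.
\end{equation}
If $q=\rk G$, evaluation at $q$ general points gives an inclusion
\begin{equation}\label{eq:pointing}
\textstyle\bigoplus_{i=1}^q\O(2y_i)\subset G^\vee
\end{equation}
of colength $e^*(G)$. The determinant of the left side varies with the $y_i$, so $e^*(G)\geq1$.

\subsection{Enlarging a linear series}
For $u\in H^0(L)$, the coboundary of the jet of $u$ in \eqref{eq:jets} is a class $\xi(u)\in\Ext^1(E_V,\O)$. For $u\in H^0(L(p))$, we likewise get $\xi_p(u)\in\Ext^1(E_V,\O(2p))$. Both are linear in $u$. Enlarge $V$ to $V^+$ by adding regular sections $u_b$, independent modulo $V$, and sections $u'_i$ with one simple pole each, at distinct points $p_i$. By \eqref{eq:jets}, $E_{V^+}$ is the extension of $E_V$ by $\bigoplus_b\O\oplus\bigoplus_i\O(2p_i)$ with classes $\xi(u_b)$ and $\xi_{p_i}(u_i')$.

If $\sigma_{\min}(A)>0$, then $H^1(\omega_C\otimes A(-2z))=0$ for all $z$. Let $\cP_A$ be the bundle with fibers $H^0(\omega_C\otimes A(-2z))$.

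\begin{lem}\label{lem:vanish}
If $\sigma_{\min}(A)>0$, then $\Hom(A,E_{H^0(L)})=0$ for $\deg L\gg0$, uniformly for $A$ in a bounded family.
\end{lem}
\begin{proof}
The dual space is $H^1\big(C\times C,((\omega_C\otimes A)\boxtimes L)(-2\Delta)\big)=H^1(\cP_A\otimes L)$.
\end{proof}

\subsection{Sums and homomorphisms}

\begin{lem}\label{lem:sums}
Suppose $T$ is a sum of subsheaves of a bundle, each with rank at most $k$ and $\mu_{\min}\geq\mu_0$. For $0<a\leq\rk T$, some subsheaf of $T$ has $\mu_{\min}\geq\mu_0$ and rank in $[a,a+k]$.
\end{lem}
\begin{proof}
Add the subsheaves one at a time. Each partial sum is a quotient of a direct sum of them.
\end{proof}

Write $D(F,Q)=\rk F\deg Q-\rk Q\deg F$ and $\hom=\dim\Hom$. Torsion sheaves have slope $+\infty$.

\begin{lem}\label{lem:hom}
If $F$ is a bundle and $\mu_{\max}(F)<\mu_{\min}(Q)$, then $\hom(F,Q)\leq(\rk F+\rk Q)D(F,Q)$.
\end{lem}
\begin{proof}
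This is clear for torsion $Q$. We use induction on the ranks $k$ and $q$ of $F$ and $Q$. Since $D$ is additive, we may assume that both are stable. If some nonzero map has rank less than $\min(k,q)$, apply the inductive hypothesis to its kernel and its image in place of $F$. Otherwise, after dualizing if necessary, every nonzero map is injective. If $\hom(F,Q)>tq$, some nonzero map drops rank at $t$ points. The saturation of its image has degree at least $\deg F+t$, so $tq\leq D(F,Q)$. Hence $\hom(F,Q)\leq D(F,Q)+q$, which suffices.
\end{proof}

\section{Overview}\label{sec:overview}

Theorem~\ref{thm:main} follows from the next two statements, the second applied to each $g<g_0$.

\begin{thm}\label{thm:large}
There is a $g_0$ such that $N_C$ is stable for a general BN-curve whenever $g\geq g_0$ and $r\geq g_0$.
\end{thm}

\begin{thm}\label{thm:fixed}
For each $g\geq2$ there is an $r_g$ such that $N_C$ is stable for a general BN-curve of genus $g$ and any degree whenever $r\geq r_g$.
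\end{thm}

\subsection{Large genus}
A destabilizing subsheaf of $E_V$ of rank $k$ has excess at least $\delta k/n$, and $\delta$ is roughly $4g+2c$. Section~\ref{sec:quot} shows that a subsheaf of corank at least $\eps n$ has excess at most roughly $g$. So the ranks between about $n/4$ and $(1-\eps)n$ are forbidden. In Section~\ref{sec:large} we use Lemma~\ref{lem:sums} to turn any destabilizing subsheaf into one of forbidden rank, for a related BN-curve.

\subsection{Fixed genus}
Section~\ref{sec:degen} splits explicit bundles $S(j,c)$ off a specialization of $E_V$. Section~\ref{sec:model} shows that the margins in these bundles grow with the rank and corank. This leaves subsheaves of $E_V$ of bounded rank or corank. We exclude them in Section~\ref{sec:fixed}, and then carry out the Euclidean algorithm. Farey neighbors also appear in \cite{clvcan,liu}. Our use of determinants to exclude a subsheaf is inspired by \cite[Section 13]{lv}.

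\section{Basic degenerations}\label{sec:degen}

The \emph{class} of a sheaf is $[F]=(\rk F,e(F)/2)$. Fix a general curve $C$. For $\gamma\geq2g$, let $N(n,\gamma)$ be the bundle $E_V$ of class $(n,\gamma)$, where $L$ is general and nonspecial and $V$ is general of codimension $\gamma-2g$.

Given distinct points $x_a\in C$ and vectors $y_a\in V^*$ off the tangent lines at $x_a$, define $E_V[2x_a\to y_a]$ by
\[E_V[2x_a\to y_a]^\vee=\{\phi\in E_V^\vee:\langle\phi,y_a\rangle\text{ vanishes on }2x_a\text{ for all }a\}.\]
The next lemma is a form of the $1$-secant degeneration of \cite{aly} and \cite[Proposition 8.4]{lv}.

\begin{lem}\label{lem:secant}
If $E_V=N(n,\gamma)$, then $N(n,\gamma+t)$ specializes to $E_V[2x_a\to y_a]$ with $t$ points $x_a$. Moreover, $N(n,\gamma+n)$ specializes to $N(n,\gamma)(2x)$.
\end{lem}
\begin{proof}
Choose $u_a\in H^0(L(x_a))$ with a pole at $x_a$. Let $V_\tau\subset H^0(L(\sum x_a))$ consist of the sections $\phi+\tau\sum\langle\phi,y_a\rangle u_a$ with $\phi\in V$. Near $x_a$, choose a coordinate $z$ with $u_a=1/z$. The map defined by $V_\tau$ has the form $f+\tau y_a/z$, where $f$ is regular and $f,f',y_a$ are independent. The equations of $E_{V_\tau}^\vee$ are solved by
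\[\langle\phi,y_a\rangle=z^2\psi,\qquad\langle\phi,f\rangle=-\tau z\psi,\qquad\langle\phi,f'\rangle=\tau\psi,\]
with $\psi$ arbitrary. Setting $\tau=0$ proves the first claim. For the second, let $n$ points $x_a$ tend to $x$, with the $y_a$ giving a basis of the fiber of $E_V$ at $x$.
\end{proof}

So it is enough to prove Theorems~\ref{thm:large} and~\ref{thm:fixed} when $c<n$.

\begin{defin}
Let $Y$ be a vector space of dimension $j$. Given $j+c$ distinct points $z_a\in C$ and nonzero vectors $y_a\in Y$, define a bundle $S$ of class $(j,c)$ by
\[S^\vee=\{\phi\in Y^*\otimes\O:\langle\phi,y_a\rangle\text{ vanishes on }2z_a\text{ for all }a\}.\]
For general data we call it $S(j,c)$.
\end{defin}

If the $y_a$ span $Y$, with space of relations $K\subset\cc^{j+c}$, there is an exact sequence
\begin{equation}\label{eq:gale}
\textstyle0\to K\otimes\O\to\bigoplus_a\O(2z_a)\to S\to0.
\end{equation}
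Placing the $y_a$ in complementary subspaces specializes $S(v+v')$ to $S(v)\oplus S(v')$. Bringing $j$ points together specializes $S(j,c+j)$ to $S(j,c)(2x)$.

\begin{lem}\label{lem:ext}
If $1\leq j\leq n-2$ and $0\leq t\leq\gamma-2g$, then $N(n,\gamma)$ specializes to an extension
\[0\to S(j,t)\to E_0\to N(n-j,\gamma-t)\to0.\]
\end{lem}
\begin{proof}
Let $E_V=N(n,\gamma-t)$, and let $P=p_1+\dots+p_j$ be general. Let $Y\subset V^*$ be spanned by the evaluations at the $p_i$. Take $E_0=E_V[2x_a\to y_a]$ with $t$ general vectors $y_a\in Y$. Restriction to $Y$ maps $E_0^\vee$ to the bundle $S^\vee$ formed from the points $p_i$ and $x_a$. Its kernel is $E_{V(-P)}^\vee$. Comparing ranks and degrees shows that it is surjective.
\end{proof}

\section{Quotients of large rank}\label{sec:quot}

In this section $C$ is general, and $g$ is large in terms of the constants in each statement.

\subsection{Bundles of small slope}
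The first estimate is in the spirit of the limit multiplicity argument of DeGeorge and Wallach \cite{dw}.

\begin{lem}\label{lem:bergman}
Fix $\theta<1$ and $\eta>0$. Every semistable bundle $B$ on $C$ with $\mu(B)\leq\theta g$ has $h^0(B)\leq\eta g\rk B$.
\end{lem}
\begin{proof}
For each rank and degree, the curves on which this fails form a closed set, by semistable reduction and semicontinuity. So it suffices to find one curve on which it holds. There are closed hyperbolic surfaces of every genus $g$ whose systoles tend to infinity with $g$ \cite[Theorem 1.1]{ks}. Take $C$ to be one of them. Then the disc $|z|<R$ of the Poincar\'e model embeds around every point of $C$, where $R\to1$ as $g\to\infty$.

We may assume $B$ is stable, and give it a projectively flat metric \cite{don}. Over such a disc it is trivial, with squared norm $|\phi|^2(1-|z|^2)^{\mu(B)/(g-1)}$. The exponent is at most $1$. The mean value inequality gives $|\phi(x)|^2\leq\|\phi\|_{L^2}^2/I$ for every section $\phi$ and point $x$, where
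\[I=\int_{|z|<R}(1-|z|^2)\,dA_{\mathrm{hyp}}=-4\pi\log(1-R^2).\]
So an orthonormal basis of $H^0(B)$ satisfies $\sum|\phi_i(x)|^2\leq\rk B/I$. Integrating gives $h^0(B)\leq4\pi(g-1)\rk B/I$, and $I\to\infty$.
\end{proof}

We combine this with a standard kernel bundle argument; compare \cite{mercat}.

\begin{lem}\label{lem:small}
Fix $\theta<1$ and $\eta>0$. Every globally generated bundle $B$ on $C$ with $\mu_{\max}(B)\leq\theta g$ has $h^0(B)\leq\rk B+\eta\deg B$.
\end{lem}
\begin{proof}
Fix $j\geq1/\eta$. By Lemma~\ref{lem:bergman}, each HN factor of slope at least $g/2j$ has $h^0\leq\eta\deg$. Passing to the quotient by these factors, we may assume $\mu_{\max}(B)<g/2j$.

Let $A$ be a general line bundle of degree $g+j$, and let $M=\ker(H^0(A)\otimes\O\to A)$. Every nonzero quotient bundle of $M^\vee$ is globally generated and nontrivial. Its degree is therefore at least the gonality, which is at least $g/2$. Hence $\mu_{\min}(M^\vee)\geq g/2j$, and $H^0(B\otimes M)=0$. It follows that
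\[(j+1)h^0(B)\leq h^0(B\otimes A)=\deg B+(j+1)\rk B.\qedhere\]
\end{proof}

\begin{lem}\label{lem:trim}
Fix $0<\theta<1$ and $0<\eta\leq1/4$. Every system $G$ contains a system $G_1$ with
\[e^*(G_1)\leq e^*(G)\quad\text{and}\quad\rk G_1\geq\rk G-2\eta e^*(G),\]
such that $G_1\subset W\otimes\O$ for some $W\subset H^0(L)$, and all HN slopes of $B=(W\otimes\O)/G_1$ exceed $\theta g$.
\end{lem}
\begin{proof}
For $W\subset H^0(L)$, put $G_W=G\cap(W\otimes\O)$ and $B_W=(W\otimes\O)/G_W$. Choose $W$ to maximize $\rk G_W-\eta\deg B_W$, and then to have least dimension. Let $G_1=G_W$. Comparison with $H^0(L)$ gives
\[(1-2\eta)(\rk G-\rk G_1)\leq\eta(e^*(G)-e^*(G_1)),\]
which proves both inequalities.

Let $B'\subset B_W$ be the part of the HN filtration with slopes above $\theta g$, and suppose $B''=B_W/B'\neq0$. By Lemma~\ref{lem:small}, $W'=\ker(W\to H^0(B''))$ has codimension at most $\rk B''+\eta\deg B''$ in $W$. Since $B_{W'}\subset B'$, we get $\rk G_{W'}\geq\rk G_W-\eta\deg B''$ and $\deg B_{W'}\leq\deg B_W-\deg B''$. This contradicts the choice of $W$.
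\end{proof}

\subsection{Ramification}

\begin{lem}\label{lem:ram}
Fix $\eps>0$ and $\nu\in\{2,3\}$. If $W\subset H^0(L)$ has dimension $w$ large in terms of $\eps$, then the image of $W\otimes\O\to P^{\nu-1}(L)$ has degree at least $(\nu+1-\eps)g$.
\end{lem}
\begin{proof}
We may assume $W$ is basepoint free, of degree $d$. Let $a_0(y)<a_1(y)<\cdots$ be its vanishing sequence at $y$. Put $\ell(y)=a_{\nu-1}(y)-\nu+1$ and $\ell=\sum_y\ell(y)$. The image has degree at least
\[\nu d+\nu(\nu-1)(g-1)-(\nu-1)\ell.\]
The Brill--Noether theorem gives $d\geq(1-1/w)g$. So it suffices to prove that $\ell\leq(1+\eta)d$, for any given $\eta>0$ and large $w$.

Degenerate $C$ to a rational curve with $g$ elliptic tails. After base change and resolution, the points with $\ell(y)>0$ specialize to smooth points, and each tail $X_i$ meets a tree of rational curves at one point $p_i$. Write $\ell=\ell_0+\sum\ell_i$, according to whether the points specialize to the tree or to $X_i$. Take the limit linear series \cite{eh}. Write the vanishing orders of its $X_i$-aspect at $p_i$ as $d-j-u_j^i$, with $0\leq u_0^i\leq u_1^i\leq\cdots$. A point $y$ has ramification weight at least $(w-\nu+1)\ell(y)$. So the Pl\"ucker inequality on the tree gives, for $2\leq J<w$,
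\[\textstyle(w-J)\big(\ell_0+\sum_iu_J^i\big)\leq wd.\]
It remains to find $J$, depending only on $\eta$, with $\ell_i\leq(1+\eta/2)u_J^i$.

Drop the index $i$ from $u^i_j$. The $j+1$ sections of highest order at $p_i$ span a series $W_j$ of degree $j+u_j$ on $X_i$. Lift $W_j$ to a subspace of $W$. The lift has weight at least $(j-1)\ell(y)$ at $y$. Specializing its Wronskian gives $(j-1)\ell_i\leq(j+1)(j+u_j)$. Fix a large $j$. Then there is a constant $U$ such that the desired bound holds whenever $J\geq j$ and $u_J\geq U$.

Take $J>\max(j,3U)$. Suppose that $u=u_J<U$ and $\ell_i>u$. For the points $y$ specializing to $X_i$, choose integers $0\leq\ell'(y)\leq\ell(y)$ with sum $u+1$. Let $Z=\sum_{\ell'(y)>0}(\ell'(y)+\nu-1)y$. This divisor imposes at most $\deg Z-u-1$ conditions on $W$, so its limit imposes at most that many on $W_J$. But $\deg Z\leq3U<J$, so the limit imposes independent conditions on the complete series of degree $J+u$. In that series $W_J$ has codimension $u-1$, a contradiction.
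\end{proof}

\subsection{The degree bound}

\begin{prop}\label{prop:universal}
Fix $0<\eps<1$ and $\nu\in\{2,3\}$. Every system $G$ on $C$ of rank at least $\eps g$ and order at least $\nu$ has $e^*(G)\geq(\nu+1-\eps)g$.
\end{prop}
\begin{proof}
We may assume $e^*(G)\leq4g$ and, by \eqref{eq:project}, that $\rk G=\lceil\eps g/4\rceil$. Apply Lemma~\ref{lem:trim} with $\theta=1-\eps/16$ and $\eta=\eps/64$. Then $\dim W\geq\eps g/8$, and the jet map factors through a generically surjective map $B\to P^{\nu-1}(L)$. We claim $\deg B\geq(\nu+1-\eps/4)g$. If $\rk B=\nu$, this is Lemma~\ref{lem:ram}. If $\rk B>\nu$, it follows from $\mu(B)>\theta g$. Now use $e^*(G)\geq e^*(G_1)=\deg B-2\rk G_1$.
\end{proof}

\begin{prop}\label{prop:key}
Fix $\eps>0$. Let $V$ define a general BN-curve, with $g$ and $n$ large and $c\leq2n$. Let $G\subset V\otimes\O$ be a system of rank $q\geq\eps n$.
\begin{enumerate}
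\item We have $e^*(G)\geq3g+2c-\eps\delta$. Hence every subsheaf of $E_V$ of corank at least $\eps n$ has excess at most $g+\eps\delta$.
\item If $g\leq4n$ and $e^*(G)\leq\delta$, then $\Gamma(G)=0$.
\end{enumerate}
\end{prop}
\begin{proof}
\textbf{Step 1: $g\leq\kappa n$ for a fixed $\kappa$.} We show that if $G$ has order at least $\nu\in\{2,3\}$, then
\begin{equation}\label{eq:key}
e^*(G)\geq(\nu+1)g+2c-\eps\delta.
\end{equation}
We may assume $e^*(G)\leq4g+2c=O(n)$. Fix a large integer $a$, and put $\theta=1-1/(2a)$. By Lemma~\ref{lem:trim}, we may assume $G=\ker(W\otimes\O\to B)$, where $\mu_{\min}(B)>\theta g$ and now $q\geq\eps n/2$. As $B$ has no trivial quotient, the fibers of $G$ span $W$, so $W\subset V$. Let $b=\rk B$.

Brill--Noether theory provides a line bundle $A$ with $\deg A\leq\theta g$, $h^0(A)\geq a$, and $h^1(A)\geq2$. Then $H^0(B^\vee\otimes A)=0$, and $h^0(A(2y))=h^0(A)$ for general $y$. By \eqref{eq:pointing},
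\[(q+b)h^0(A)\leq h^0(G^\vee\otimes A)\leq qh^0(A)+e^*(G).\]
So $b\leq e^*(G)/a$.

General sections $f_1,\dots,f_b\in W$ give an inclusion $\O^b\subset B$. This inclusion and the $f_i$ determine the map $\varphi\colon B\to P^{\nu-1}(L)$. They therefore determine the space
\[W^+=\{f\in H^0(L):\text{the jet of $f$ lies in }\varphi(H^0(B))\}\supset W.\]
For fixed $(C,L)$, these data vary in a family of dimension at most $b(\deg B+h^0(L))=O(bn)$. Put $i=\dim(V\cap W^+)$ and $t=i+c-\dim W^+$. For given $W^+$, having these values is a condition of codimension $it$ on $V$. Since $V$ is general and $i\geq\eps n/2$, we get $t=O(b)$, with a constant independent of $a$. So $2t\leq\eps\delta/2$ if $a$ is large.

Extend $W\to H^0(B)$ to a lift $W^+\to H^0(B)$ of the jet map. The kernel $G^+$ of $W^+\otimes\O\to B$ is a system of order at least $\nu$. It contains $G$, has the same degree as $G$, and has rank at least $q+c-t$. Thus $e^*(G)\geq e^*(G^+)+2c-2t$. Proposition~\ref{prop:universal}, applied to $G^+$, gives \eqref{eq:key}.

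\medskip\noindent
\textbf{Step 2: $g>\kappa n$.} Fix a large integer $a$, and let $t=\lfloor g/((a+1)(r+1))\rfloor$. Let $C_1,\dots,C_t$ be general BN-curves of genus $a(r+1)$ and degree $(a+1)r$; these have $\rho=0$. Let $C_0$ be a general BN-curve of genus $g-t(a+1)(r+1)$ and degree $d-t(a+1)r$; it has the same $\rho$ as $C$. Move each $C_i$ by a projectivity and attach it to $C_0$ along a set $Z_i$ of $r+2$ points in linear general position. The resulting stable map $X\to\pp^r$ has degree $d$ and genus $g$.

By the Gieseker--Petri theorem, $H^1(T_{\pp^r}|_{C_i})=0$ for all $i$, and $H^0(T_{\pp^r}|_{C_i})=H^0(T_{\pp^r})$ for $i\geq1$. So $T_{\pp^r}|_{C_i}(-Z_i)$ has no cohomology for $i\geq 1$. Hence $H^1(T_{\pp^r}|_X)=0$, and $X$ is a BN-curve.

Take the flat limit on $X$ of the quotient $V^*\otimes\O\to G^\vee$. Modulo torsion, its restriction to $C_i$ is dual to a system $G_i$ of rank $q$, and $\deg G^\vee\geq\sum\deg G_i^\vee$. By Step 1,
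\[\textstyle e^*(G)\geq\sum_{i\geq1}e^*(G_i)\geq(3-\eps)ta(r+1).\]
Since $c\leq2g/\kappa$, this proves (1) if $a$ and then $\kappa$ are chosen large.

\medskip\noindent
\textbf{Step 3: Part (2).} Suppose $\Gamma(G)$ contains $\Delta$, so that $G$ has order at least $3$. Apply \eqref{eq:project} $\lfloor q/2\rfloor$ times, and then \eqref{eq:key} with a smaller $\eps'$. This gives $e^*(G)\geq4g+2c-\eps'\delta+\lfloor q/2\rfloor>\delta$, because $\delta\leq20n$.

Suppose $\Gamma(G)$ has a component $\Gamma\neq\Delta$. We claim $\deg\Gamma_y\geq g/2$. Then \eqref{eq:project} gives $e^*(G)\geq qg/2>\delta$. Since the Jacobian of $C$ has endomorphism ring $\mathbb{Z}$, the class $A=\O(\Gamma_y+ty)$ is independent of $y$ for some integer $t$. If $t\geq0$, then $h^0(A)\geq\max(2,t+1)$, and the claim follows from the Brill--Noether theorem. If $t<0$, then $A(|t|y)$ has a section that does not vanish at $y$. For general $y$ this forces $H^1(A((|t|-1)y))=0$, so $\deg\Gamma_y\geq g$.
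\end{proof}

\section{Curves of large genus}\label{sec:large}

We prove Theorem~\ref{thm:large}. Take $\eps=1/100$, take $g$ and $n$ large, and assume $c<n$. Then $\delta\geq3.9g$, so $g+\eps\delta<0.27\delta$. Put $\sigma_0=\delta/n$. Suppose $E_V$ is not stable, and let $F$ be an intermediate semistable subbundle, of rank $k$, with $\sigma(F)\geq\sigma_0$.

\subsection{Quotients of small rank}

\begin{lem}\label{lem:smallq}
Every quotient bundle $Q$ of $E_V$ with $0<\rk Q\leq\eps n$ has $\sigma(Q)>\sigma_0$.
\end{lem}
\begin{proof}
Suppose not. We may take $Q$ semistable. If $s>0$, then $g>n$, so $\deg Q\leq2\eps n+\eps\delta<g/2$. This is impossible, because $\det Q$ is globally generated of positive degree.

Let $s=0$. Let $V_j$ be a general nonspecial series of dimension $n+j+2$ and codimension $c$. Let $T_j$ be the sum of all semistable subsheaves of $E_{V_j}^\vee$ with rank at most $\eps n$ and $\mu\geq-2-\sigma_0$. Then $T_0\neq0$. For general $p$, the series $V_{j+1}(-p)$ is a general $V_j$. So $T_{j+1}$ contains a copy of $T_j$ that lies in $V_{j+1}(-p)\otimes\O$, while $T_{j+1}$ itself does not lie there. Hence $\rk T_j>j$. By Lemma~\ref{lem:sums}, $V_n\otimes\O$ contains a system $G$ with rank in $[2\eps n,3\eps n]$ and $e^*(G)\leq3\eps\delta$. This contradicts Proposition~\ref{prop:key}.
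\end{proof}

So $F$ has corank greater than $\eps n$, and Proposition~\ref{prop:key} gives $k<0.27n$.

\subsection{The case $g\geq2r$}
Let $C'$ be a general BN-curve of degree $d-r+1$ and genus $g'=g-r$, with series $V'$. Put $\delta'=e(E_{V'})=\delta-4r+2$ and $\sigma'=\delta'/n$. Let $R$ be a general rational normal curve in a hyperplane, meeting $C'$ at $r+1$ points $p_0,\dots,p_r$. We use the following results of Larson and Vogt \cite[Lemmas 5.7, 5.8, and 8.1, and Theorem 1.4]{lv}.
\begin{enumerate}
\item The union $C'\cup R$ is a BN-curve, and $N_{C'\cup R}(-1)|_R\simeq\O_{\pp^1}(3)^n$.
\item Fix the $p_i$. Projection from $p_0$ sends $R$ to a rational normal curve $\bar R$ through the images of $p_1,\dots,p_r$, and sends $T_{p_0}R$ to a point $t\in\bar R$. For general $R$, the pair $(\bar R,t)$ is general.
\item The bundle $N_{C'}$ satisfies interpolation. In particular, $\sigma_{\max}(E_{V'})\leq\lceil\sigma'\rceil$.
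\end{enumerate}

The bundle $B_R=N_{C'\cup R}(-1)|_{C'}$ is obtained from $E_{V'}$ by allowing a simple pole at each $p_i$, in the direction of $R$. By (1), the limit of $F$ gives a subsheaf of $B_R$ of rank $k$ with $\sigma\geq\sigma_0-3>\sigma'+1$. Let $T_R$ be its maximal destabilizing subsheaf. By (3), $T_R\not\subset E_{V'}$. So $T_R$ has a local section with a pole at some $p_i$. The space of choices $(p_0,\dots,p_r,R)$ is irreducible, so we may assume that this happens at $p_0$ for a general choice.

Project from $p_0$. The quotient $E_{V'}/\O(2p_0)$ is $E_{V'(-p_0)}$. Let $\bar B$ be its modification at $p_1,\dots,p_r$ toward $\bar R$. Then $B_R/\O(2p_0)$ is obtained from $\bar B$ by allowing a pole at $p_0$ in the direction of $t$. Let $T_t$ be the intersection of $\bar B$ with the image of $T_R$. It has colength $1$ in that image, so $\sigma_{\min}(T_t)>\sigma'$. Also, the image of $T_t$ in the fiber $\bar B_{p_0}$ contains the direction of $t$.

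By (2), we can vary $t$ while keeping $\bar B$ fixed. The resulting directions span a subspace of $\bar B_{p_0}$ of dimension at least $n-2$. So $\sum_tT_t$ has rank at least $n-2$. Lemma~\ref{lem:sums} gives $T\subset\bar B$ with rank in $[0.7n,0.97n]$ and $e(T)\geq0.7\delta'$. The annihilator of $T\cap E_{V'(-p_0)}$ is a system in $V'\otimes\O$ of rank at least $\eps n$. Proposition~\ref{prop:key} now gives
\[0.7\delta'-r\leq e(T\cap E_{V'(-p_0)})\leq g'+\eps\delta'.\]
This is false, because $\delta'\geq3.9g'$ and $r\leq g'$.

\subsection{The case $g<2r$}
Here $s\leq1$, so the projection of a general BN-curve from a general point on it is again a general BN-curve. Let $V_j$ be the series obtained by $j\leq0.3n$ such projections; the excess stays equal to $\delta$. Let $T_j\subset E_{V_j}$ be the saturation of the sum of all semistable subsheaves with rank at most $k$ and $\sigma\geq\sigma_0$.

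We have $\rk T_j<0.27n$. Otherwise Lemma~\ref{lem:sums} would give a subsheaf with excess at least $0.27\delta$ and corank at least $0.16n$, contrary to Proposition~\ref{prop:key}. By \eqref{eq:pointing}, projection from a general point $p$ therefore embeds $T_j$ in $T_{j+1}$. Since $T_0\neq0$, there is a $j$ with $\rk T_j=\rk T_{j+1}>0$.

Let $G$ be the annihilator of $T_j$. Then $G(-p)$ is the annihilator of $T_{j+1}$. Proposition~\ref{prop:key}(2) gives $\Gamma(G)=0$, so $e(T_j)=e(T_{j+1})$ by \eqref{eq:project}. Therefore
\begin{equation}\label{eq:iso}
T_j\to T_{j+1}\quad\text{is an isomorphism.}
\end{equation}
Write $T=T_{j+1}$, and write $U\subset H^0(M)$ for the series $V_{j+1}$.

\medskip\noindent
\textbf{Case 1: $s=1$.} Here $M=\omega_C(-p_1-\dots-p_i)$ for general points, with $p_i=p$. The class $\det T$ is a symmetric rational function of these points. By \eqref{eq:iso} it does not depend on $p_i$, so it depends only on $C$. The strong Franchetta theorem \cite{mestrano} says that every rational point of the Picard scheme of the generic curve is a power of $\omega_C$. But $0<\deg T\leq0.54n+g+\eps\delta<2g-2$, a contradiction.

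\medskip\noindent
\textbf{Case 2: $s=0$.} A general $V_j$ has the form $U+\langle u\rangle$, with $p$ and $u\in H^0(M(p))$ general. By \eqref{eq:iso} and linearity, $\xi_p(u)|_T=0$ for general $p$ and all $u\in H^0(M(p))$.

We claim that $\xi(u)|_T=0$ for all $u\in H^0(M)$. Let $0\to\O\to\tilde T\to T\to0$ be the corresponding extension. For general $p$, the map $\O\to\O(2p)$ extends uniquely to $\tilde T$. Let $I$ be the quotient of $\tilde T$ by the common kernel of these maps, and let $i=\rk I$. Then $I$ embeds in $\bigoplus_{a=1}^i\O(2p_a)$ for general $p_a$. Suppose $i\geq2$. Since $I/\O$ is a quotient of $T$, we have $\deg I>2(i-1)$. So $\O(2\sum p_a)\otimes\det I^{-1}$ is effective of degree at most $1$. This is impossible, as these classes move in at least two dimensions. Hence $i=1$, and $\O\subset I\subset\O(2p)$ for general $p$. So $I=\O$, which proves the claim.

It follows that $T\to E_U$ lifts to $E_{H^0(M(Z))}$ for a general effective divisor $Z$ of any degree. This contradicts Lemma~\ref{lem:vanish}, and completes the proof of Theorem~\ref{thm:large}. \qed

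\section{The bundles $S(j,c)$}\label{sec:model}

From now on, $C$ is a fixed general curve of genus $g\geq2$.

\subsection{Farey stability}
Put $\langle(k,a),(j,c)\rangle=kc-ja$, so that $D(F,Q)=2\langle[F],[Q]\rangle$. Integral classes $v_-,v_+$ of positive rank are \emph{neighbors} if $\langle v_-,v_+\rangle=1$. A primitive integral class $v$ of rank at least $2$ is the sum of a unique pair of neighbors, its \emph{parents}. Given neighbors, we write classes as $\alpha v_-+\beta v_+$.

\begin{defin}
A bundle $E$ of primitive integral class, with parents $v_\pm$, is \emph{Farey stable} if every intermediate subsheaf $F$ has $\alpha\geq1$ and $\beta\leq0$. Equivalently, $\sigma(E/F)\geq\sigma(v_+)$ and $\sigma(F)\leq\sigma(v_-)$.
\end{defin}

\begin{lem}\label{lem:farey}
Let $v_\pm$ be neighbors of ranks $j_\pm\geq2$. Let $E_\pm$ be bundles of classes $v_\pm$. Suppose that each is Farey stable, or has all intermediate margins at least $2/\min(j_-,j_+)$.
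\begin{enumerate}
\item Every subsheaf of $E_+$ other than $0$ and $E_+$ has $\alpha\geq1$ and $\beta\leq0$. Every subsheaf of $E_-$ other than $0$ and $E_-$ has $\alpha\geq1$ and $\beta\leq-1$.
\item In an extension of $E_+$ and $E_-$, in either order, an intermediate subsheaf has $\alpha\geq1$ and $\beta\leq0$ unless its graded pieces are $E_+$ and $0$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (2) follows from (1) by adding classes. A subsheaf of colength $\ell$ in $E_\pm$ has class $v_\pm+\frac\ell2(j_+v_--j_-v_+)$, which satisfies (1).

Let $F\subset E_+$ be intermediate. If $E_+$ is Farey stable, then $\alpha=\langle[F],v_+\rangle\geq1$. Also, $v_-$ is the lower parent of $v_+$ plus a nonnegative multiple of $v_+$. So $\sigma(F)\leq\sigma(v_-)$, that is, $\beta\leq0$. Under the other hypothesis, $m(F)=2\alpha/j_+$ gives $\alpha\geq\max(1,j_+/j_-)$, and then $\rk F<j_+$ gives $\beta<0$. For $E_-$, apply the same argument to quotients.
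\end{proof}

\subsection{A tangent space estimate}
Fix general points $z_a$. The bundles $S$ form a family over $\cY=(\pp Y)^{j+c}$. Consider a point of $\cY$ where $Y=\bigoplus Y_i$ and $S=\bigoplus S_i$, with $S_i=S(j_i,c_i)$ and $c_i\leq j_i$.

\begin{lem}\label{lem:tangent}
Let $F=\bigoplus F_i$ with $F_i\subset S_i$, and let $Q_i=S_i/F_i$. The relative Quot scheme over $\cY$ has dimension at most $\dim\cY+\sum_{i,l}h_{il}$ at $F$, where
\[h_{il}=\begin{cases}\langle[S_i],[S_l]\rangle-c_ic_l&\text{if }F_i=S_i\text{ and }F_l=0,\\ \hom(F_i,Q_l)&\text{otherwise.}\end{cases}\]
\end{lem}
\begin{proof}
The tangent space has dimension $\dim\cY+\hom(F,S/F)-\rk o$, where $o\colon T\cY\to\Ext^1(F,S/F)$ is the obstruction map. The torus scaling the $Y_i$ splits $o$ into weight pieces. For $i\neq l$, the piece $o_{il}$ takes values in $\Ext^1(F_i,Q_l)$, and comes from moving the vectors $y_a\in Y_i$ toward $Y_l$.

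Suppose $F_i=S_i$ and $F_l=0$. Up to a constant, $\hom(S_i,S_l)-\rk o_{il}$ is the dimension of a weight space in the tangent space, so it is upper semicontinuous. Specialize $S_i$ to a sum of $j_i-c_i$ bundles $\O(2z)$ and $c_i$ bundles $\O(2z_1+2z_2)$, and likewise $S_l$. The quantity then becomes a sum over pairs of summands.

A source $\O(2z)$ contributes at most $0$ with a target of degree $2$, and at most $1$ with a target of degree $4$. A source $\O(2z_1+2z_2)$ has no maps to a target $A$ of either kind. Its obstruction is the pushout of \eqref{eq:gale} along the section $1\in H^0(A)$. This vanishes only if $1\in H^0(A(-2z_1))+H^0(A(-2z_2))$. Both spaces are zero unless $h^0(A)=3$. In that case they span a general chord of a nondegenerate plane curve, which misses the point $1$. So this source contributes $-1$. The total is at most $(j_i-c_i)c_l-c_ij_l$, as claimed.
\end{proof}

\subsection{Stability}
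We will use the fact that if $\deg A=-1$, then $A(2z)$ is effective for only finitely many $z$.

\begin{lem}\label{lem:one}
Form $S$ of class $(j,1)$ from general vectors, general points $z_1,\dots,z_j$, and any other point $z_0$. Suppose $F\subset S$ is an intermediate subbundle with $e(F)\geq1$. Then $e(F)=1$, and $Q=S/F$ is a line bundle of degree $3$. For two indices $a,b\geq1$, the maps from $\O(2z_a)$ and $\O(2z_b)$ to $Q$ are nonzero, and $z_a,z_b$ determine $Q$ up to finitely many choices. The sheaf $F_0=F\cap\bigoplus_{a\geq1}\O(2z_a)$ has colength $2$ in $F$ and maps nontrivially to every summand.
\end{lem}
\begin{proof}
We have $-1\leq e(F_0)\leq0$. Since $F_0\neq F$, the fiber of $F_0$ at $z_0$ contains the general vector $y_0$. So $F_0$ maps nontrivially to every summand. Choose $I$ such that $F_0\to\bigoplus_{a\in I}\O(2z_a)$ is generically an isomorphism. Its cokernel is nonzero, since there are no maps between distinct summands. So the cokernel has length $1$, say at $x$. Thus $e(F_0)=-1$ and $e(F)=1$.

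For each $b\notin I$ with $b\geq 1$, there is an $a\in I$ with $\O(2z_b+x-2z_a)$ effective. Then $x$ is a base point of $\omega_C(2z_a-2z_b)$, so $z_a$ and $z_b$ determine $x$ up to finitely many choices. A second such index $b'$ would make $\O(x-2z_{a'})(2z_{b'})$ effective with $z_{b'}$ general, which is impossible. So $Q=\O(2z_b+x)$, and the remaining claims follow.
\end{proof}

\begin{prop}\label{prop:S}
If $v=(j,c)$ is primitive with $j\geq2$, then $S(v)$ is Farey stable. Consequently every $S(j,c)$ is semistable.
\end{prop}
\begin{proof}
Twisting by $\O(2x)$ preserves Farey stability, so we may assume $0<c<j$. We use induction on $j$.

\medskip\noindent
\textbf{Case 1: $c=1$.} We must exclude the subbundles in Lemma~\ref{lem:one} when $z_0$ is general. The sections of $Q$ given by the maps $\O(2z_a)\to Q$ sum to zero. If only two were nonzero, then $\deg Q\geq4$. So $Q(-2z)$ is effective for a third point $z$, which is general relative to $Q$. This is impossible, as $h^0(Q)\leq2$.

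\medskip\noindent
\textbf{Case 2: $2\leq c\leq j-2$.} Both parents have rank at least $2$. Specialize to $S(v_-)\oplus S(v_+)$. By Lemma~\ref{lem:farey}, a subsheaf violating Farey stability has limit $S(v_+)$. By Lemma~\ref{lem:tangent}, the Quot scheme has dimension less than $\dim\cY$ there, a contradiction.

\medskip\noindent
\textbf{Case 3: $c=j-1\geq2$.} Now $v_+=(1,1)$. The proof of Lemma~\ref{lem:farey} still applies, except that a subsheaf of colength $1$ in $S(v_+)$ has $\alpha=1/2$. So it suffices to show that $\Hom(A,S(v))=0$ for every line bundle $A$ of degree $3$. We may assume $g=2$: degenerate $C$ to a curve of genus $2$ carrying all the $z_a$, joined at one point to a curve on which $S$ is trivial.

The bundle $\omega_C\otimes A$ embeds $C$ as a quintic in $\pp U$, where $U=H^1(A^{-1})$ has dimension $4$. Let $T_z\subset U$ be the cone over the tangent line at $z$. By \eqref{eq:gale}, a nonzero map $A\to S$ gives a nonzero map $\tau\colon K^*\to U$ with $\tau(k_a)\in T_{z_a}$, where the $k_a$ are the coordinate functionals. The pairs $(z_a,k_a)$ are $2c+1$ general points of $C\times\pp K^*$.

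If $\rk\tau\geq2$ and its image is not a tangent line, these conditions have codimension $4c+2$, while $(A,[\tau])$ has $4c+1$ parameters. If the image is a tangent line, they have codimension at least $4c$, while there are $2c+2$ parameters. If $\rk\tau=1$, at most $c-1$ of the $k_a$ lie in its kernel, so the tangent lines at four general points are concurrent. But for each $A$, the points on two tangent lines form a set of dimension at most $1$, and each lies on finitely many tangent lines. This leaves only three parameters. So no case occurs.
\end{proof}

Cases 2 and 3 also show the following, for primitive $v=(j,c)$ with $2\leq c<j$:
\begin{equation}\label{eq:only}
\text{the only intermediate subsheaf of $S(v_-)\oplus S(v_+)$ with $\sigma\geq\sigma(v)$ is $S(v_+)$.}
\end{equation}

\subsection{Growth of margins}

\begin{defin}
A sequence of integral classes $v=(j,c)$ with $j\to\infty$ and $c/j\to\lambda\in(0,1]$ is \emph{admissible} if either $\lambda$ is irrational, or the classes stay within bounded distance of the multiples of one primitive class $w$.
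\end{defin}

\begin{prop}\label{prop:growth}
Along an admissible sequence, there are constants $\eps>0$ and $M$ such that every subsheaf $F$ of $S(v)$ or $N(v)$, of rank $k$ and corank $q$, has $m(F)\geq\eps\min(k,q)-M$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:ext}, $N(v)$ specializes to an extension of $N(2,2g)$ by $S(v-(2,2g))$. A piece of bounded rank and degree changes margins by a bounded amount. So it suffices to treat $S(v)$. In the rational case we may, for the same reason, assume $v=tw$.

Specialize $S(v)$ to a direct sum $\bigoplus S_i$, chosen below. The subsheaf $F$ lies on a component of the relative Quot scheme that dominates $\cY$. This component is invariant under the torus scaling the $Y_i$. By Borel's fixed point theorem, it contains a point $\bigoplus F_i\subset\bigoplus S_i$. Lemma~\ref{lem:tangent} then gives
\begin{equation}\label{eq:nonneg}
\textstyle\sum_{i,l}h_{il}\geq0.
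\end{equation}
Write $m=m(F)$.

\medskip\noindent
\textbf{Case 1: $v=tw$.} Use $t$ summands of class $w$, and let $J$ be their rank. They are stable, and $m=\sum m(F_i)$. So at most $Jm$ of the $F_i$ differ from both $0$ and $S_i$. Let $f$ and $f'$ count the indices with $F_i=S_i$ and with $F_i=0$. Then $f\geq k/J-Jm$ and $f'\geq q/J-Jm$. These $ff'$ pairs have $h_{il}\leq-1$. For all other pairs, Lemma~\ref{lem:hom} gives $h_{il}\leq2J^2(m(F_i)+m(F_l))$. So \eqref{eq:nonneg} yields $ff'\leq4J^2tm$. It follows that $m\geq\min(k,q)/32J^3$.

\medskip\noindent
\textbf{Case 2: $\lambda$ is irrational.} Choose neighbors $v_\pm=(j_\pm,c_\pm)$ with $0<c_-/j_-<\lambda<c_+/j_+<1$. Take both ranks so large that $c_-c_+>32J$, where $J=\max(j_-,j_+)$. Eventually $v$ is a nonnegative integral combination of $v_\pm$, and we use summands of these two classes. They are stable and pairwise nonisomorphic.

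Let $f$ count the summands of class $v_+$ with $F_i=S_i$, and let $F^\circ$ be the sum of the other $F_i$. Let $f'$ count the summands of class $v_-$ with $F_l=0$, and let $Q^\circ$ be the sum of the other $Q_l$. By Lemma~\ref{lem:farey}, $\sigma_{\max}(F^\circ)\leq\sigma(v_-)$ and $\sigma_{\min}(Q^\circ)\geq\sigma(v_+)$. Write
\[[F^\circ]=av_--bv_+,\qquad[Q^\circ]=-a'v_-+b'v_+,\qquad a,b,a',b'\geq0.\]
At most $a$ stable factors of $F^\circ$ have class $v_-$, and at most $b'$ stable factors of $Q^\circ$ have class $v_+$. Treating factors of equal slope separately, Lemma~\ref{lem:hom} and \eqref{eq:nonneg} give
\begin{equation}\label{eq:count}
ff'c_-c_+\leq4J(ab'+bf'+a'f)+a+b'.
\end{equation}

The margin is a linear function of the class. Put $x=-m(v_+)$ and $y=m(v_-)$; both tend to positive limits. Computing $m$ from $F$ and from its quotient gives
\[ay+bx=fx+m,\qquad a'y+b'x=f'y+m.\]
Suppose $m\leq\eps\min(k,q)$, with $\eps$ small. Since $k\leq J(f+a)$ and $q\leq J(f'+b')$, the ratios $f/k$ and $f'/q$ are bounded below by a positive constant. Shrinking $\eps$, we get $m\leq fx$ and $m\leq f'y$. Then $ab'\leq4ff'$, $b\leq2f$, and $a'\leq2f'$. So the right side of \eqref{eq:count} is at most $32Jff'+O(f+f')$. This bounds $\min(f,f')$, and hence $\min(k,q)$. Since $m\geq0$ by semistability, the proposition follows.
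\end{proof}

\section{Curves of fixed genus}\label{sec:fixed}

For $r\geq g$ a general BN-curve is nonspecial, so Theorem~\ref{thm:fixed} concerns the bundles $N(n,\gamma)$.

\subsection{The case $\gamma<4g$}
The next proof uses Abel's method of elimination. The $4g$ points in it also appear in \cite[Section 6]{ds}.

\begin{lem}\label{lem:abel}
Every system $G$ of rank at least $q_0=2^{4g}$ has $e^*(G)\geq4g$.
\end{lem}
\begin{proof}
Let $A\in\Pic^{g-3}C$ be general. By \eqref{eq:pointing}, $h^0(G^\vee\otimes A)=e^*(G)$. The curve $y\mapsto A(2y)$ meets the theta divisor $\Theta$ transversely at $4g$ points $y_i$. Each gives a section of $G^\vee\otimes A$, through the map $A(2y_i)\to G^\vee\otimes A$. These sections are independent if the $y_i$ impose independent conditions on a general fiber $G_x$. We show that they do.

Locally the $y_i$ are nonconstant holomorphic functions of $A$, with level sets $\Theta-2y_i$. These divisors are distinct, since $2y_i\not\sim2y_l$ for $i\neq l$. So the differentials $dy_i$ are generically pairwise independent.

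Suppose there is a relation $\sum_i(P_i\phi)(y_i)=0$ for all $\phi\in G_x$. Here the $P_i$ are differential operators whose coefficients are meromorphic in $A$, and $P_1\neq0$. At the start they have order $0$. For $i\neq1$ with $P_i\neq 0$, divide by the leading coefficient of $P_i$. Then differentiate along a vector field that kills $y_i$ but not $y_1$. This lowers the order of $P_i$, or removes it. It raises the order of $P_1$ by exactly one, and the other orders by at most one. Repeating, we remove every $P_i$ except $P_1$, which ends with order less than $2^{4g}$. Thus $G_x$ satisfies a linear differential equation of order less than $\dim G_x$, a contradiction.
\end{proof}

\begin{prop}\label{prop:base}
Fix $\gamma$ with $2g\leq\gamma<4g$. For large $n$, the bundle $N(n,\gamma)$ is stable, and it is Farey stable if $(n,\gamma)$ is primitive.
\end{prop}
\begin{proof}
Put $c=\gamma-2g$, so that $2c\leq\gamma-1$. Let $F$ be intermediate, of rank $k$ and corank $q$. We claim that $e(F)\leq0$ or $m(F)\geq1/\gamma$.

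If $q<q_0$, the quotient has excess at least $1$, so $m(F)\geq1-o(1)$. If $q\geq q_0$, Lemma~\ref{lem:abel} gives $e(F)\leq2c$. This gives $m(F)\geq1-o(1)$ when $k\geq\lfloor n/2\rfloor-q_0$. For smaller $k$, specialize to an extension of $N(\lfloor n/2\rfloor,2g)$ by $S(\lceil n/2\rceil,c)$. The image of $F$ in the quotient has excess at most $0$, by Lemma~\ref{lem:abel}. So $e(F)\leq4ck/n$, and $m(F)\geq2k/n\geq e(F)/\gamma$. This proves the claim, and stability.

If the parents have ranks $n_\pm$, Farey stability asks that $m(F)\geq2k/(nn_-)$ and $m(F)\geq2q/(nn_+)$. Since $\gamma n_\pm\geq n-1$, both follow from the claim.
\end{proof}

\subsection{The Euclidean algorithm}

\begin{lem}\label{lem:det}
In Lemma~\ref{lem:ext}, suppose $j\geq2$. Suppose every subsheaf of $E_0$ of class $u$ has the same determinant as $S(j,t)$ or as $N(n-j,\gamma-t)$. Then $N(n,\gamma)$ has no subsheaf of class $u$.
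\end{lem}
\begin{proof}
Suppose it has one. Fix $V$ and the $x_a$. Then every $E_V[2x_a\to y_a]$ has a subsheaf of class $u$. The $y_a$ vary in a rational variety. Choose a generically finite multisection of the relative Quot scheme over it, of degree $m$, and take determinants. This gives a family of zero-cycles on $\Pic C$. They and their limits are all rationally equivalent.

Let the $y_a$ tend to general vectors in the span of $P$. The limit cycle is
\[m_1[A_1(2P)]+m_2[A_2(-2P)],\qquad m_1+m_2=m,\]
where $A_1$ and $A_2$ do not depend on $P$. For some $m_1$, the class of this cycle is therefore constant as $P$ varies in $C^j$. By the theorem of Mumford and Roitman \cite{mumford,roitman}, every holomorphic $2$-form has zero trace along a family of rationally equivalent zero-cycles. But the trace here is $4m$ times the pullback under the Abel--Jacobi map of $C^j$. This is nonzero for some $2$-form, because $g\geq2$ and $j\geq2$.
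\end{proof}

\begin{prop}\label{prop:euclid}
\leavevmode
\begin{enumerate}
\item Let $v$ be primitive, with parents of rank at least $2$. If $N(v')$ is defined and satisfies the hypothesis of Lemma~\ref{lem:farey} for one parent $v'$, then $N(v)$ is Farey stable.
\item Let $w$ be primitive of rank at least $2$. If $N(tw)$ is stable, then so is $N((t+1)w)$.
\end{enumerate}
\end{prop}
\begin{proof}
Apply Lemma~\ref{lem:ext}, with subbundle $S(v-v')$ or $S(w)$. This subbundle is Farey stable by Proposition~\ref{prop:S}. The limit of an offending subsheaf has one graded piece equal to zero and the other equal to the whole factor. In (1) this is Lemma~\ref{lem:farey}, and in (2) it holds because both factors are stable of the same slope. Now apply Lemma~\ref{lem:det}.
\end{proof}

\subsection{Bounded rank and corank}

\begin{prop}\label{prop:bounded}
Consider an admissible sequence $v=(n,\gamma)$ with $\gamma/n\to\lambda$, and fix a rank and a degree. Eventually $N(v)$ has no stable subsheaf $A$ of this rank and degree with $\sigma(A)\geq2\lambda$, and no such stable quotient $A$ with $\sigma(A)\leq2\lambda$.
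\end{prop}
\begin{proof}
Suppose otherwise. Write $N(v)=E_V$, so that $h^0(L)=n+c+2$ and $c/n\to\lambda$.

\medskip\noindent
\textbf{Step 1: A dimension count.} For a subsheaf $A$, let $H$ be the image of $\xi\colon H^0(L)\to H^1(A^\vee)$, and let $H_z=\ker(H\to H^1(A^\vee(2z)))$. For a quotient $A$, let $H$ be the image of $V^*\to H^0(A)$, and let $H_z=H(-2z)$. In both cases $H\neq0$; for a subsheaf this follows from Lemma~\ref{lem:vanish}. Let $\cH\subset H\otimes\O$ be the subbundle with general fiber $H_z$. Then $\cH_z\subset H_z$ for all $z$. Put $h=\dim H$ and $h'=\rk\cH$. The pairs $(A,H)$ form a bounded family, and we may assume $h$ and $h'$ are constant.

For a quotient, the map $H^0(L)^*\to V^*\to H$ is a tensor of rank $h$. It lies in $H^0(\cH\otimes L)$, which has dimension $h'(n+c)+O(1)$. Containing the span of this tensor imposes $hc$ conditions on $V$. Since $V$ is general, $h'(n+c)\geq hc-O(1)$.

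For a subsheaf, view $\xi$ as a functional on $H^0(\omega_C\otimes A)\otimes H^0(L)$. By construction it factors through $H^0(\omega_C\otimes A\otimes P^1(L))$, so it kills $H^0(\cP_A\otimes L)$. The image of $\cP_A\to H^*\otimes\O$ has rank $h-h'$. So $\xi$ lies in a subspace of $H\otimes H^0(L)^*$ of dimension $h'(n+c)+O(1)$, determined by $(A,H)$. The inclusion $V\subset\ker\xi$ imposes $h(n+2)$ conditions on $V$. Hence $h'(n+c)\geq hn-O(1)$.

In the limit we obtain
\begin{equation}\label{eq:ratio}
h'(1+\lambda)\geq h\ \text{ for a subsheaf},\qquad h'(1+\lambda)\geq h\lambda\ \text{ for a quotient}.
\end{equation}
Fix one pair $(A,H)$. If $\lambda$ is irrational, then \eqref{eq:ratio} and the inequality on $\sigma(A)$ are strict, and they persist for a nearby rational number. So we may assume $\lambda=b/j$, where $w=(j,b)$ is primitive and $1\leq b\leq j$.

\medskip\noindent
\textbf{Step 2: A determinant.} Let $S$ be a bundle of class $w$, with data $(z_a,y_a)$. In the two cases, the vectors $y_a$ define a map
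\[\textstyle\Phi\colon\bigoplus_a\cH_{z_a}\to H\otimes Y,\qquad\text{respectively}\qquad\Phi\colon H\otimes Y^*\to\bigoplus_aH/\cH_{z_a}.\]
A nonzero element of $\ker\Phi$ gives a nonzero map $A\to S$, respectively $S\to A$. So
\begin{equation}\label{eq:alt}
\text{if $\ker\Phi\neq0$, then $S\simeq A$, or $S$ has an intermediate subsheaf with $\sigma\geq\sigma(w)$.}
\end{equation}
For general $z_a$ we have $\det S\not\simeq\det A$. Since $S(w)$ is stable, $\Phi$ is generically injective. By \eqref{eq:ratio}, its source and target must then have equal dimension.

\medskip\noindent
\textbf{Step 3: $b\geq2$.} Fix general $z_a$. At the point $S(w_-)\oplus S(w_+)$ of $\cY$, the map $\Phi$ is a sum of two nonsquare blocks. So $\det\Phi$ vanishes on an irreducible hypersurface through this point. By \eqref{eq:alt} and \eqref{eq:only}, the relative Quot scheme has dimension at least $\dim\cY-1$ at $S(w_+)$. Both parents have positive excess, so Lemma~\ref{lem:tangent} bounds this dimension by $\dim\cY-2$, a contradiction.

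\medskip\noindent
\textbf{Step 4: $b=1$.} Number the points $z_0,\dots,z_j$, and take the vectors general. Then $\ker\Phi$ is the kernel of the square map $H\to\bigoplus H/\cH_{z_a}$, respectively $\bigoplus\cH_{z_a}\to H$. For general $z_1,\dots,z_j$, its determinant is a section of a fixed line bundle in the variable $z_0$, and it vanishes at $z_0=z_1$. Its divisor has constant class, so it is not supported on $z_1,\dots,z_j$. Choose a zero $z_0$ distinct from these points. Then $\ker\Phi\neq0$.

Let $j\geq2$. Then $\det S$ is not constant, because $z_1,\dots,z_j$ move it in at least two dimensions and $z_0$ in only one. So $S\not\simeq A$. By \eqref{eq:alt} and Lemma~\ref{lem:one}, $j=2$ and $S$ is an extension of two line bundles $Q$ and $F$ of degree $3$. Thus $A$ is one of them. If $A\simeq Q$, then $A(-2z_1)$ is effective for general $z_1$, which is impossible. If $A\simeq F$, then $A^{-1}(2z_0+2z_a)$ is effective for $a=1,2$. Then $z_0$ determines $(z_1,z_2)$ up to finitely many choices, which is also impossible.

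Let $j=1$. Then $A\simeq S$ is a line bundle of degree $4$, and $h=2h'>0$. For a quotient, $h'=h-2$, so $h=4>h^0(A)$. For a subsheaf, $H^\perp\subset H^0(\omega_C\otimes A)$ has dimension $g+3-h$, and $h'=2-\dim H^\perp$. This gives $h'=g+1>2$, which is impossible.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fixed}}
We first claim that along any admissible sequence,
\begin{equation}\label{eq:gap}
\text{there is an $\eps>0$ such that eventually all intermediate margins of $N(v)$ are at least $\eps$.}
\end{equation}
Otherwise Proposition~\ref{prop:growth} gives, along a subsequence, subbundles of bounded rank or corank whose margins converge to a nonpositive limit. Pass to a stable subsheaf of maximal slope, or to a stable quotient of minimal slope. Its rank and degree are bounded, again by Proposition~\ref{prop:growth}. This contradicts Proposition~\ref{prop:bounded}.

Now suppose Theorem~\ref{thm:fixed} fails. By Lemma~\ref{lem:secant}, there are classes $(n,\gamma)$ with $n\to\infty$ and $\gamma<n+2g$ for which $N(n,\gamma)$ is not stable. We may assume $\gamma/n\to\lambda\in[0,1]$.

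\medskip\noindent
\textbf{Case 1: $\lambda=0$.} Fix a large integer $M$. We show by induction on $\gamma$ that if $\gamma/n<1/M$, then $N(n,\gamma)$ is stable, and Farey stable when its class is primitive. For $\gamma<4g$ this is Proposition~\ref{prop:base}. Let $\gamma\geq4g$. If the class is primitive, both parents have rank at least $2$ and ratio at most $1/M$. One of them has second coordinate at least $2g$, and hence ratio less than $1/M$. So Proposition~\ref{prop:euclid}(1) applies. If the class is $tw$ with $t\geq2$, apply Proposition~\ref{prop:euclid}(2) to $(t-1)w$.

\medskip\noindent
\textbf{Case 2: $\lambda>0$.} Call neighbors $v_\pm$, of ranks $n_\pm\geq2$, \emph{good} if both $N(v_\pm)$ are defined and have all intermediate margins at least $2/\min(n_-,n_+)$. Every primitive class strictly between two neighbors has its parents in the closed interval that they bound. So by induction and Proposition~\ref{prop:euclid}(1), $N(v)$ is stable for every primitive $v$ in a good interval. By Proposition~\ref{prop:euclid}(2), it is stable for every $v$ in that interval.

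If $\lambda$ is irrational, \eqref{eq:gap} shows that consecutive convergents of $\lambda$ are eventually good. Their interval is a neighborhood of $\lambda$.

If $\lambda$ is rational, let $w$ be the corresponding primitive class. Let $v_0$ be a neighbor of $w$ on either side. By \eqref{eq:gap}, the neighbors $v_0+tw$ and $v_0+(t+1)w$ are good for large $t$. These intervals cover a punctured neighborhood of $\lambda$. Finally, $N(tw)$ is stable for large $t$, again by \eqref{eq:gap}.

\medskip
In every case $N(n,\gamma)$ is eventually stable, a contradiction. This proves Theorem~\ref{thm:fixed}, and with it Theorems~\ref{thm:main} and~\ref{thm:conj}. \qed

\begin{thebibliography}{99}

\bibitem{afo} M. Aprodu, G. Farkas, and A. Ortega, \emph{Restricted Lazarsfeld--Mukai bundles and canonical curves}, Adv. Stud. Pure Math. \textbf{69} (2016).

\bibitem{aly} A. Atanasov, E. Larson, and D. Yang, \emph{Interpolation for normal bundles of general curves}, Mem. Amer. Math. Soc. \textbf{257} (2019).

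\bibitem{cjl} I. Coskun, E. Jovinelly, and E. Larson, \emph{Stability of normal bundles of Brill--Noether curves in $\pp^4$}, arXiv:2608.01511.

\bibitem{clv3} I. Coskun, E. Larson, and I. Vogt, \emph{Stability of normal bundles of space curves}, Algebra Number Theory \textbf{16} (2022).

\bibitem{clvcan} I. Coskun, E. Larson, and I. Vogt, \emph{The normal bundle of a general canonical curve of genus at least $7$ is semistable}, J. Eur. Math. Soc.

\bibitem{survey} I. Coskun, E. Larson, and I. Vogt, \emph{Stability of natural bundles on curves}, arXiv:2602.03944.

\bibitem{cs} I. Coskun and G. Smith, \emph{Stability of normal bundles of Brill--Noether curves}, Math. Ann. (2025).

\bibitem{dw} D. DeGeorge and N. Wallach, \emph{Limit formulas for multiplicities in $L^2(\Gamma\backslash G)$}, Ann. of Math. \textbf{107} (1978).

\bibitem{don} S. Donaldson, \emph{A new proof of a theorem of Narasimhan and Seshadri}, J. Differential Geom. \textbf{18} (1983).

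\bibitem{ds} R. Du and H. M. Sun, \emph{Asymptotic stability of higher-order kernel bundles on curves}, arXiv:2612.24167.

\bibitem{el} L. Ein and R. Lazarsfeld, \emph{Stability and restrictions of Picard bundles, with an application to the normal bundles of elliptic curves}, in Complex Projective Geometry, Cambridge Univ. Press, 1992.

\bibitem{eh} D. Eisenbud and J. Harris, \emph{Limit linear series: basic theory}, Invent. Math. \textbf{85} (1986).

\bibitem{ks} M. Katz and S. Sabourau, \emph{Logarithmic systolic growth for hyperbolic surfaces in every genus}, arXiv:2407.02041.

\bibitem{lv} E. Larson and I. Vogt, \emph{Interpolation for Brill--Noether curves}, Forum Math. Pi \textbf{11} (2023).

\bibitem{liu} X. Liu, \emph{Normal bundles of hyperelliptic curves and uniform propagation of semistability}, arXiv:2610.12854.

\bibitem{mercat} V. Mercat, \emph{Le probl\`eme de Brill--Noether pour des fibr\'es stables de petite pente}, J. Reine Angew. Math. \textbf{506} (1999).

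\bibitem{mestrano} N. Mestrano, \emph{Conjecture de Franchetta forte}, Invent. Math. \textbf{87} (1987).

\bibitem{mumford} D. Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. \textbf{9} (1968).

\bibitem{roitman} A. Roitman, \emph{On $\Gamma$-equivalence of zero-dimensional cycles}, Math. USSR Sb. \textbf{15} (1971).

\end{thebibliography}

\end{document}
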